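\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fr}{\mathfrak r}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\epsilon}

\title[The polynomial Carleson--Radon transform]{The polynomial Carleson--Radon transform\\ {\normalsize Resonances of all degrees}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

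\begin{abstract}
Let $\gamma:\R^k\to\R^n$ be a polynomial map and let $K$ be a Calder\'on--Zygmund kernel. We show that
\[
\sup_{\deg P\le d}\ \sup_{0<r<R}\Big|\int_{r<|t|<R}f(x-\gamma(t))\,e^{2\pi iP(t)}K(t)\,dt\Big|
\]
is bounded on $L^p(\R^n)$ for all $1<p<\infty$, uniformly in the coefficients of $\gamma$. For the paraboloid this solves the problem of Pierce and Yung in every dimension, with no restriction on the phases. For curves and phases built from arbitrary positive real powers of $t$, we give a necessary and sufficient condition for boundedness.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns operators that integrate over a submanifold, as Radon transforms do, and take a supremum over modulations, as Carleson's operator does. Write $e(a)=e^{2\pi ia}$. Given a map $\gamma:\R^k\setminus\{0\}\to\R^n$ and a space $V$ of real phases, set
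\[
\cC_{\gamma,V}f(x):=\sup_{P\in V}\ \sup_{0<r<R}\Big|\int_{r<|t|<R}f(x-\gamma(t))\,e(P(t))\,K(t)\,dt\Big|.
\]
Throughout, $K\in C^1(\R^k\setminus\{0\})$ satisfies
\[
|t|^k|K(t)|+|t|^{k+1}|\nabla K(t)|\le 2,\qquad \Big|\int_{r<|t|<R}K\Big|\le1\quad(0<r<R).
\]
A real polynomial $\phi$ on $\R^n$ is a \emph{resonance} if, for every $x$, the function
\[
R_x\phi(t):=\phi(x)-\phi(x-\gamma(t))
\]
belongs to $V$. In that case $\cC_{\gamma,V}(e(\phi)f)=\cC_{\gamma,V}f$.

\subsection{Statement of the main results}

\begin{mthm}\label{A}
Let $k,n,d\ge1$. Let $\gamma:\R^k\to\R^n$ be a polynomial map of degree at most $d$, and let $V$ consist of all real polynomials on $\R^k$ of degree at most $d$. Then
\[
\|\cC_{\gamma,V}f\|_{L^p}\le C_{k,d,p}\|f\|_{L^p},\qquad 1<p<\infty .
\]
\end{mthm}

For real exponents, let $[t]^a$ stand for $|t|^a$ or $\operatorname{sgn}(t)|t|^a$. The choice may differ from one occurrence to the next.

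\begin{mthm}\label{B}
Let $k=1$, $K(t)=1/t$, and
\[
\gamma(t)=([t]^{\alpha_1},\dots,[t]^{\alpha_n}),\qquad V=\operatorname{span}\{[t]^{\beta_1},\dots,[t]^{\beta_j}\}.
\]
Assume that the $\alpha$'s are positive and distinct, and that the $\beta$'s are positive and distinct. An $\alpha$ may equal a $\beta$. Consider the condition
\begin{itemize}
\item[$(*)$] if $\phi$ is a polynomial, $P_x\in V$, and $R_x\phi(t)=P_x(t)$ for all $x$ and all $t$ in one of the two half-lines, then this identity holds for all $x$ and all $t\ne0$.
\end{itemize}
If $(*)$ holds, then $\cC_{\gamma,V}$ is bounded on $L^p(\R^n)$ for all $1<p<\infty$. If $(*)$ fails, then it is bounded for no such $p$, even when the truncations are replaced by the principal value.
\end{mthm}

\begin{remark}\label{examples}
i) Condition $(*)$ holds whenever no $\beta$ equals an $\alpha$. The case $n=2$, $j=1$ of this statement is the main theorem of Hsu and Lie \cite{HL1}. The case $n=2$, $j\ge2$ is the one-dimensional non-resonant problem left open there.

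ii) Condition $(*)$ can fail. The operator with phases $at$ is bounded along $(t,t^2)$ and unbounded along $(t,t|t|)$. Both assertions about $(*)$ are checked in Section \ref{final}.
\end{remark}

\subsection{Motivation and historical background}

For $\gamma(t)=t$, Main Theorem \ref{A} is the polynomial Carleson theorem. Linear phases are due to Carleson, Hunt and Sj\"olin \cite{Ca,Hu,Sj}, and phases without linear term to Stein and Wainger \cite{SW}. The general case is due to Lie \cite{Li} for $k=1$; see Zorin-Kranich \cite{ZK} for all $k$. Pierce and Yung \cite{PY} asked for the analogue along the paraboloid $(t,|t|^2)$. The known cases are best ordered by the degree of their resonances.

\begin{itemize}
\item \emph{No resonance, $k\ge2$.} Restricted spaces of phases were treated in \cite{PY} and \cite{AMPY}. Further spaces of homogeneous phases were treated recently by Zhang \cite{Zha} and Zhu \cite{Zhu}.
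\item \emph{No resonance, $k=1$.} After the model problems of \cite{GPRY}, Beltran, Guo and Hickman \cite{BGH} handled the phases $at^3$ on the parabola. Hsu and Lie \cite{HL1} handled three arbitrary distinct monomials.
\item \emph{Degree one.} Becker \cite{B2} obtained the first result, for $k\ge2$ and a restricted range of $p$. Hsu and Lie \cite{HL2} then proved the full range in all dimensions for the phases $a\cdot(t,|t|^2)$, with $a$ orthogonal to a fixed nonzero vector of $\R^k\times\{0\}$. On the parabola these are the phases $at^2$. This is the closest earlier result.
\item \emph{Degree two and higher.} Already the phases $at$ on the parabola have the resonance $x_1^2+x_2$. This case is Problem 1 of \cite{HL2}, where higher resonances are identified as the main remaining difficulty. Becker \cite{B1} proved bounds for a mollified operator, with a logarithmic loss.
\end{itemize}

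Main Theorem \ref{A} covers all these regimes. Together with Main Theorem \ref{B}, it settles the list of problems in \cite[Section 1.2]{HL1}, with the real exponents there taken positive and $\alpha_1\ne\alpha_2$.

\subsection{Plan of the proof; main ideas}

Both results come from one statement. Call $(\gamma,V)$ \emph{admissible} if the following hold.
\begin{itemize}
\item[(A0)] Each $\gamma_j$ is real analytic on $\R^k\setminus\{0\}$ and positively homogeneous of some degree $\alpha_j>0$. The space $V\neq\{0\}$ is spanned by finitely many functions of the same kind.
\item[(A1)] On each component of $\R^k\setminus\{0\}$, the $\gamma_j$ are linearly independent and no nonzero element of $V$ vanishes identically.
\item[(A2)] If $k=1$, then $(*)$ holds.
\end{itemize}

\begin{theorem}\label{C}
If $(\gamma,V)$ is admissible, then $\cC_{\gamma,V}$ is bounded on $L^p(\R^n)$ for $1<p<\infty$.
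\end{theorem}

Let $\cQ$ be the space of resonances of degree at most $D$, modulo constants. Here $D=D(\gamma,V)$ is a large integer fixed in Section \ref{curved}. Put $\|P\|=\sup_{0<|t|\le1}|P(t)|$. The main step is an inverse theorem at one scale.

\begin{theorem}\label{single}
Let $(\gamma,V)$ be admissible, and let $\chi$ be supported in $\{1/4\le|t|\le1\}$ with $\|\chi\|_{C^1}\lesssim1$. Let $X\subset[0,1]^n$, let $P:X\to V$ be bounded and measurable, and put
\[
T_Xf(x)=\1_X(x)\int f(x-\gamma(t))\,e(P_x(t))\,\chi(t)\,dt .
\]
Suppose that $m\ge1$ and
\[
|\{x\in X:\|P_x-R_x\phi\|<2^m\}|\le2^{-m}\qquad\text{for every }\phi\in\cQ .
\]
Then $\|T_X\|_{2\to2}\lesssim\exp(-m^c)$, where $c=c(\gamma,V)>0$.
\end{theorem}

No bound on the size of $P$ enters this estimate. The proof of Theorem \ref{C} has three parts.
\begin{itemize}
\item Section \ref{multi} deduces Theorem \ref{C} from Theorem \ref{single}. We use the mass, antichains and forests of Fefferman \cite{Fe}, adapted to polynomial phases as in \cite{Li,ZK}. The new difficulty is that $P_x$ does not determine $\phi$.
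\item Section \ref{osc} shows that, if $T_X$ is large, then $P$ approximately solves a linear functional equation on a large set. The exact solutions of this equation are polynomial vector fields, and they need not be gradients. We therefore run an iteration that improves the approximation to $P$ and reduces the curl at the same time. Reducing an oscillatory estimate to a level set problem is an idea that appears in \cite{CDR,HL1}.
\item Section \ref{level} classifies the approximate solutions. As in Gowers' work \cite{Go}, we apply inverse sumset theorems to the graph of a function. We use the bounds of Sanders \cite{Sa} and a version of the symmetry argument of Green and Tao \cite{GT}.
\end{itemize}
The two Main Theorems are deduced in Section \ref{final}.

\section{Some notation and basic facts}

Fix an admissible pair. The constants $c,C>0$ may depend on it and may change from line to line. We write $\Omega$ for a component of $\R^k\setminus\{0\}$, and $\A$ for an annulus $\{t\in\Omega:1/C\le|t|\le C\}$. Put $t_\tau=\exp(\tau)t$, and let a dot denote the derivative in $\tau$ at $\tau=0$. The dot is an automorphism of $V$. The vector
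\[
v(t):=\dot\gamma(t)=(\alpha_j\gamma_j(t))_j
\]
has linearly independent coordinates on $\Omega$.

\begin{lemma}\label{vdc}
Let $W$ be a finite-dimensional space of real analytic functions on a connected open set, with any norm, and let $Y$ be a compact subset. For $0\ne w\in W$ and $\chi$ supported in $Y$,
\[
|\{z\in Y:|w(z)|\le\eps\|w\|\}|\lesssim\eps^c,\qquad
\Big|\int e(w)\chi\Big|\lesssim\|\chi\|_{C^1}(1+\|\nabla w\|)^{-c}.
\]
\end{lemma}

This is the usual finite type estimate \cite[Chapter VIII]{St}. The type is bounded because the unit sphere of $W$ is compact. The first bound also applies to vector-valued $w$. It shows that $\|w\|\lesssim\mu^{-C}\eta$ whenever $|w|\le\eta$ on a subset of $Y$ of measure $\mu$. The second bound remains true, with a smaller $c$, when $\chi$ is the indicator of a cube.

In particular, the image under $\gamma$ of a $C^1$ density on $\A$ has Fourier transform $O(|\xi|^{-c})$. By Sobolev embedding, convolution with this measure maps $L^2$ to $L^q$ for some $q>2$. Hence the operators of Theorem \ref{single} satisfy
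\begin{equation}\label{small}
\|T_X\|_{2\to2}\lesssim|X|^c,\qquad\|T_X\1_Y\|_{2\to2}\lesssim|Y|^c .
\end{equation}

\begin{lemma}\label{arc}
For $0<r\le1$,
\[
\int_\A\Big|\frac1{2r}\int_{-r}^re(\xi\cdot\gamma(t_\tau))\,d\tau\Big|\,dt\lesssim(r|\xi|)^{-c}.
\]
\end{lemma}

\begin{proof}
The derivative $\xi\cdot v(t_\tau)$ of the phase is a real exponential sum with at most $n$ terms. So $[-r,r]$ splits into $O(1)$ intervals on which it is monotone, with modulus either at least or at most $\eps|\xi|$. The former intervals contribute $O(1/(\eps r|\xi|))$. The latter contribute $O(\eps^c)$ after integration in $t$. Take $\eps=(r|\xi|)^{-1/2}$.
\end{proof}

For $s\in\Z$ let $\delta_sx=(2^{s\alpha_j}x_j)_j$ and $B(x,s)=x+\delta_s[-1,1]^n$. Let $M$ be the maximal operator over these balls. A \emph{box of scale $s$} is a set $\prod_j2^{\lfloor s\alpha_j\rfloor}[i_j,i_j+1)$ with $i\in\Z^n$. A box $J$ carries its scale $s(J)$, and $J'\subset J$ is understood to include $s(J')\le s(J)$. The box of scale $s$ containing $x$ is $J_s(x)$.

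Put $\|P\|_s=\sup_{0<|t|\le2^s}|P(t)|$, and let $\|\psi\|_J$ be the oscillation of $\psi$ on $J$. The space $\cQ$ is invariant under translations and dilations, and $R_x\psi$ vanishes for all $x$ only if $\psi$ is constant. By scaling, for $P\in V$, $\psi\in\cQ$ and $l\ge0$,
\begin{gather}
\|P\|_{s-l}\lesssim2^{-cl}\|P\|_s,\qquad \sup_{x\in J}\|R_x\psi\|_{s(J)}\sim\|\psi\|_J,\label{norm1}\\
2^{-Cl}\|\psi\|_{B(x,s)}\lesssim\|\psi\|_J\lesssim2^{-cl}\|\psi\|_{B(x,s)}\quad\text{if }J\subset B(x,s),\ s(J)=s-l.\label{norm2}
\end{gather}

As usual, write $K=\sum_sK_s$, where $K_s$ has mean zero, is supported in $\{2^{s-2}\le|t|\le2^s\}$, and $2^{sk}K_s(2^s\cdot)$ is bounded in $C^1$. Define
\begin{gather*}
H_sf(x)=\int f(x-\gamma(t))K_s(t)\,dt,\qquad H^*f=\sup_{a\le b}\Big|\sum_{s=a}^bH_sf\Big|,\\
M_\gamma f(x)=\sup_s2^{-sk}\int_{|t|\le2^s}|f(x-\gamma(t))|\,dt .
\end{gather*}
The operator $M_\gamma$ is bounded on $L^p$ for $p>1$; see \cite{DR}. Fix an even smooth probability density $\varphi$ supported in the unit ball. Let $\varphi_s$ be its $L^1$-normalized dilate by $\delta_s$, and put $H_s^lf=\varphi_{s-l}*H_sf$. Let $\Pi_s$ be smooth Littlewood--Paley projections to $|\delta_s\xi|\sim1$ with $\sum_s\Pi_s=1$.

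\begin{lemma}\label{radon}
The operator $H^*$ is bounded on $L^p(\ell^q)$ for $1<p,q<\infty$. Moreover, for $l\ge0$,
\[
\Big\|\sup_{a\le b}\Big|\sum_{s=a}^b(H_s-H_s^l)f\Big|\Big\|_2\lesssim2^{-cl}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
We follow the method of \cite{DR}. The multipliers of $H_s\Pi_{s+i}$ and $(H_s-H_s^l)\Pi_{s+i}$ are $O(2^{-c|i|})$ and $O(2^{-c(|i|+l)})$. Fix $i$ and split $s$ into $O(1)$ residue classes. Each partial sum is then a difference of two smooth frequency truncations of the full sum, so it is dominated by $M$ of that sum. This gives the same bounds in $L^2$ for the maximal partial sums, and proves the second assertion.

The $\ell^\infty$-valued kernel of $f\mapsto(\sum_{s=a}^bH_s\Pi_{s+i}f)_{a\le b}$ has H\"ormander constant $O(1+|i|)$. By vector-valued Calder\'on--Zygmund theory \cite{RRT}, the operator has norm $O(1+|i|)$ on every $L^p(\ell^q)$. Interpolate with $L^2(\ell^2)$ and sum in $i$.
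\end{proof}

\section{Decomposition of the operator. Reduction to Theorem \ref{single}}\label{multi}

In this section we prove Theorem \ref{C}, assuming Theorem \ref{single}.

\subsection{Discretization}

Up to an error $O(M_\gamma f)$, it suffices to bound
\[
Tf(x)=\sum_{s=s_-(x)}^{s_+(x)}T_sf(x),\qquad T_sf(x)=\int f(x-\gamma(t))e(P_x(t))K_s(t)\,dt .
\]
Here $P$ is bounded and measurable, the $s_\pm$ are measurable with values in $[-s_*,s_*]$, and the bounds must not depend on these choices. For each bounded set $G$ we shall find $G'\subset G$ such that
\begin{equation}\label{goal}
|G'|\ge|G|/2,\qquad\|\1_{G'}Tf\|_p\lesssim_p\|f\|_p\quad(1<p<\infty).
\end{equation}
This gives weak type $(p,p)$ for every such $p$, and hence strong type.

Let $m\in\{1,2,4,\dots\}$. For a box $J$ with $|s(J)|\le s_*$ and for $\phi\in\cQ$, put
\[
E_m(J,\phi)=\{x\in G\cap J:\|P_x-R_x\phi\|_{s(J)}<2^m\}.
\]
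Call $(J,\phi)$ \emph{$m$-heavy} if $|E_m(J,\phi)|>2^{-m}|J|$. For $x\in G$, let $s_m(x)$ be the largest $s\ge-s_*$ for which some $m$-heavy pair $(J,\phi)$ satisfies
\[
J\supset J_s(x),\qquad\|P_x-R_x\phi\|_s<2^m .
\]
Put $s_m(x)=-\infty$ if there is no such $s$, and put $s_{1/2}=-\infty$. These conditions are open in $\phi$, so $s_m$ is measurable. It increases with $m$, and it equals $s_*$ for large $m$ almost everywhere. Thus, on $G$,
\[
T=\sum_mT^{(m)},\qquad T^{(m)}f(x)=\sum_{s\in\sigma(x)}T_sf(x),
\]
where $\sigma(x)=(s_{m/2}(x),s_m(x)]\cap[s_-(x),s_+(x)]$. From now on $m$ is fixed.

Suppose that $m\ge2$ and that $E_{m/2}(J,\phi)$ contains a point with $s_{m/2}<s(J)$. Then $(J,\phi)$ is not $m/2$-heavy. So Theorem \ref{single} applies, after rescaling, in each box of scale $s$. It gives the following bound, which is trivial for $m=1$:
\begin{equation}\label{diag}
\|\1_{\{x\in G:\,s_{m/2}(x)<s\}}T_s\|_{2\to2}\lesssim\eps_m:=\exp(-m^c).
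\end{equation}

\begin{lemma}\label{sparse}
Let $Z\subset G$ and $\phi\in\cQ$. Suppose that $a(x)\in\sigma(x)$ and $\|P_x-R_x\phi\|_{a(x)}<2^{m/2}$ for $x\in Z$. Then, for $h\ge0$,
\[
\int_Z\ \inf_{J_{a(x)}(x)}h\ dx\lesssim2^{-m/2}\int h .
\]
\end{lemma}

\begin{proof}
We may assume $m\ge2$. Cover $Z$ by the maximal boxes $J$ that contain none of the boxes $J_{a(x')}(x')$, $x'\in Z$. The parent $\hat J$ of $J$ contains such a box, so $(\hat J,\phi)$ is not $m/2$-heavy. Each $x\in Z\cap J$ has $a(x)\ge s(\hat J)$, so it lies in $E_{m/2}(\hat J,\phi)$. Hence $|Z\cap J|\lesssim2^{-m/2}|J|$. On $Z\cap J$ the integrand is at most $\inf_Jh$.
\end{proof}

\subsection{Selection of the tops}

Choose constants $C_0\ll C_1\ll C_2\ll C_3$, and put $N=2^{C_0m}$ and $L_i=C_im$. Go through the boxes $I$ in decreasing order of scale. As long as the unmarked part of some $E_m(I,\phi)$ has measure greater than $2^{-m-1}|I|$, mark that part and call $\ft=(I_\ft,\phi_\ft):=(I,\phi)$ a \emph{top}. Then
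\begin{equation}\label{pack}
\sum_\ft|I_\ft|\le2^{m+1}|G|.
\end{equation}

Let $I^*=\bigcup_{x\in I}B(x,s(I)+C)$. Let $I^{**}$ be a larger neighbourhood of the same form, which contains every box $I'$ with $s(I')\le s(I)$ and $I'^*\cap I^*\ne\emptyset$. Let $G_1$ be the set of $x\in G$ that lie in at most $N$ of the sets $I_\ft^{**}$. By \eqref{pack}, $|G\setminus G_1|\le2^{-m-2}|G|$.

Delete the tops whose boxes miss $G_1$. The remaining sets $I_\ft^*$ have overlap at most $N$. Indeed, among those containing a given point, take one of least scale and consider a point of $G_1$ in its box.

Let $x\in G_1$ have $\sigma(x)\ne\emptyset$, and let $(J,\phi)$ be the heavy pair that defines $s_m(x)$. A part of $E_m(J,\phi)$ of measure greater than $2^{-m-1}|J|$ was marked by tops with $I_\ft\supset J$. There are at most $N$ of these. For one of them, $\ft=\ft(x)$, we therefore have $\|R_y(\phi-\phi_\ft)\|_{s(J)}\le2^{m+1}$ for all $y$ in a subset of $J$ of density at least $2^{-m-1}/N$. Lemma \ref{vdc} and \eqref{norm1} give $\|\phi-\phi_\ft\|_J\le N^C$. Thus
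\begin{equation}\label{top}
J_s(x)\subset I_{\ft(x)},\qquad\|P_x-R_x\phi_{\ft(x)}\|_s\le N^C\qquad(s\in\sigma(x)).
\end{equation}

\subsection{Treatment of the antichains}

\begin{proposition}\label{anti}
Let $Z\subset G_1$, and let $a(x)\in\sigma(x)$ for $x\in Z$. Then $\mathcal Af(x)=\1_Z(x)T_{a(x)}f(x)$ satisfies $\|\mathcal A\|_{p\to p}\lesssim_pm^{-3}$ for $1<p<\infty$.
\end{proposition}

\begin{proof}
We have $|\mathcal Af|\lesssim M_\gamma f$. By interpolation, it suffices to prove
\begin{equation}\label{antigoal}
\|\mathcal A^*g\|_2^2\lesssim(m\eps_m^2+2^{-cm})|Y|\qquad\text{for }|g|\le\1_Y .
\end{equation}
Let $g_{\ft,s}$ be the restriction of $g$ to $\{x\in Z:\ft(x)=\ft,\ a(x)=s\}$, and let $g_s=\sum_\ft g_{\ft,s}$. Put
\[
U_{\ft,s}=e(-\phi_\ft)T_s^*g_{\ft,s},\qquad h_{\ft,s}=\varphi_{s-L_1}*U_{\ft,s},\qquad F_s=\sum_\ft e(\phi_\ft)h_{\ft,s}.
\]

\emph{Removal of high frequencies.} Conjugation by $e(\phi_\ft)$ replaces the phase $P_x$ by $w=P_x-R_x\phi_\ft$, and $\|w\|_s\le N^C$. For fixed $w$ we get a convolution whose multiplier is $O(N^C(1+|\delta_s\xi|)^{-c})$, and the same holds for its normalized derivatives in $w$. Sobolev embedding in $w$ and duality give
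\[
\|\Pi_{s-l}U_{\ft,s}\|_2\lesssim N^C\min(1,2^{-cl})\|g_{\ft,s}\|_2 .
\]
Hence, for all $l\in\Z$,
\[
\|\Pi_{s-l}(U_{\ft,s}-h_{\ft,s})\|_2\lesssim N^C2^{-c(L_1+|l|)}\|g_{\ft,s}\|_2 .
\]
For fixed $\ft$ and $l$ these pieces are almost orthogonal in $s$. Also $U_{\ft,s}-h_{\ft,s}$ is supported in $I_\ft^*$. Using the overlap bound and \eqref{diag}, we obtain
\[
\Big\|\mathcal A^*g-\sum_sF_s\Big\|_2\lesssim2^{-m}\|g\|_2,\qquad\|F_s\|_2\lesssim\eps_m\|g_s\|_2 .
\]
So the terms $\langle F_s,F_{s'}\rangle$ with $|s-s'|<2L_1$ contribute $O(m\eps_m^2|Y|)$.

\emph{Distant scales.} Fix $\ft$ and $s$, and write $\phi=\phi_\ft$ and $h=h_{\ft,s}$. Let $\tilde h(x)$ be the average of $|U_{\ft,s}|$ over $B(x,s-L_1+C)$, so that $\|\tilde h\|_1\lesssim\|g_{\ft,s}\|_1$. For $s'\le s-2L_1$,
\[
|\langle e(\phi)h,F_{s'}\rangle|\le\int|g_{s'}(x)|\int\Big|\int h(x-\gamma(t)-z)\,e(w_{x,z}(t))K_{s'}(t)\,dt\Big|\,\varphi_{s'-L_1}(z)\,dz\,dx,
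\]
where
\[
w_{x,z}=P_x-R_x\phi_{\ft(x)}-R_{x-z}(\phi-\phi_{\ft(x)})\in V .
\]
Replacing $h(x-\gamma(t)-z)$ by $h(x)$ changes the inner integral by $O(2^{-cL_1}\tilde h(x))$. The map $z\mapsto w_{x,z}$ is a polynomial whose value at $0$ is $P_x-R_x\phi$. Apply Lemma \ref{vdc} first in $t$ and then in $z$. The remaining integral in $(t,z)$ is
\[
\lesssim|h(x)|\,(1+\|P_x-R_x\phi\|_{s'})^{-c}.
\]
Moreover $|h(x)|\lesssim\inf_{J_{s'}(x)}\tilde h$, and the $g_{s'}$ have disjoint supports. Where $\|P_x-R_x\phi\|_{a(x)}\ge2^{m/2}$ we use the decay just found. Elsewhere we use Lemma \ref{sparse}. This gives
\[
\sum_{s'\le s-2L_1}|\langle e(\phi)h,F_{s'}\rangle|\lesssim2^{-cm}\|g_{\ft,s}\|_1 .
\]
Summing over $\ft$ and $s$ proves \eqref{antigoal}.
\end{proof}

\subsection{Construction of the forests}

For a box $J$, consider the tops with $I_\ft\supset J$; there are at most $N$. Join two of them if $\|\phi_\ft-\phi_{\ft'}\|_J<1$. A \emph{tile} is a pair $(J,\omega)$, where $\omega$ is a connected component of this graph. Its \emph{class} is $\lfloor\log_2\#\omega\rfloor$. Write $(J',\omega')\le(J,\omega)$ if $J'\subset J$ and $\omega\subset\omega'$. When $J'\subset J$, each component at $J$ lies in a single component at $J'$.

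Fix a class $j$. A set with fewer than $2^{j+1}$ elements cannot contain two disjoint sets with at least $2^j$ elements each. Hence the tiles of class $j$ above a given tile of class $j$ form a chain. We call its maximal element $\fr=(I_\fr,\omega_\fr)$ the \emph{root}. Write $s(\fr)=s(I_\fr)$, and let $\phi_\fr$ be the polynomial of one top in $\omega_\fr$.

Suppose that a tile $(J,\omega)$ of class $j$ has root $\fr$, and that $J\subset I_{\fr'}$ for another root $\fr'$ of class $j$. Then $\omega_{\fr'}$ is not contained in $\omega$, so it is disjoint from $\omega$. Consequently
\begin{equation}\label{sep}
\|\phi_\fr-\phi_{\fr'}\|_J\ge1 .
\end{equation}
The same reasoning shows that roots of class $j$ whose boxes share a point have disjoint sets $\omega_\fr$. So their boxes have overlap at most $N$.

By \eqref{pack}, the root boxes of all classes have total measure at most $N^C|G|$. Remove from $G_1$ every point $x$ such that $x\in I_\fr$ and $B(x,s(\fr)-L_1)\not\subset I_\fr$ for some root $\fr$. The remaining set $G_2$ satisfies
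\begin{equation}\label{exc}
|G\setminus G_2|\le2^{-m-1}|G|.
\end{equation}

For $x\in G_2$ and $s\in\sigma(x)$, consider the tile $(J_s(x),\omega)$ with $\ft(x)\in\omega$. Its class is monotone in $s$. This splits $\sigma(x)$ into $O(m)$ intervals, and on each of them the class and the root are constant. Remove the first $L_3$ and the last $L_3$ scales from each interval. The removed scales form $O(m^2)$ operators to which Proposition \ref{anti} applies.

Fix $j$ again, and let $[a(x),b(x)]$ be what is left of the interval of class $j$. Let $E_\fr$ be the set of $x\in G_2$ for which this interval is nonempty and the root is $\fr$. These sets are disjoint. At the scale $b(x)+L_3$, the polynomials $\phi_\fr$ and $\phi_{\ft(x)}$ come from the same component, so their distance is at most $N$. By \eqref{top} and \eqref{norm1},
\begin{equation}\label{close}
\|P_x-R_x\phi_\fr\|_s\le2^{-m}2^{-c(b(x)-s)}\qquad(x\in E_\fr,\ s\le b(x)).
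\end{equation}
Up to an error $O(2^{-m}M_\gamma f)$, the contribution of class $j$ is therefore $\sum_\fr T_\fr f$, where
\[
T_\fr f(x)=\1_{E_\fr}(x)\,e(\phi_\fr(x))\sum_{s=a(x)}^{b(x)}H_s(e(-\phi_\fr)f)(x).
\]

\subsection{Treatment of the forests}

\begin{proposition}\label{forest}
For $1<p<\infty$ there is $c_p>0$ such that $\|\sum_\fr T_\fr\|_{p\to p}\lesssim_p2^{-c_pm}$.
\end{proposition}

\begin{proof}
By the choice of $G_2$, the function $T_\fr f$ depends only on $f\1_{I_\fr}$. For all $1<p,q<\infty$, Lemma \ref{radon} gives
\[
\Big\|\sum_\fr T_\fr f\Big\|_p\le\Big\|\Big(\sum_\fr H^*(e(-\phi_\fr)f\1_{I_\fr})^q\Big)^{1/q}\Big\|_p\lesssim_{p,q}N^{1/q}\|f\|_p .
\]
Since $q$ may be taken as large as we like, interpolation reduces the proposition to $p=2$.

\emph{One tree.} Define $T_\fr^l$ with $H_s^l$ in place of $H_s$. Then $\|T_\fr-T_\fr^l\|_{2\to2}\lesssim2^{-cl}$. The kernel $\kappa_s$ of $H_s^l$ is supported in $B(0,s+C)$. For $s'\le s$ it satisfies
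\begin{equation}\label{holder}
|\kappa_s(y)-\kappa_s(y')|\lesssim2^{Cl}2^{-c(s-s')}|B(0,s)|^{-1}\qquad\text{if }y-y'\in B(0,s').
\end{equation}
With $f'=e(-\phi_\fr)f$, it follows that
\[
|T_\fr^lf(x)|\lesssim2^{Cl}\inf_{J_{a(x)}(x)}\Big(Mf+\sup_{a\le b}\Big|\sum_{s=a}^bH_s^lf'\Big|\Big).
\]
Lemmas \ref{radon} and \ref{sparse}, with \eqref{close}, give $\|T_\fr^l\|_{2\to2}\lesssim2^{Cl-m/4}$. Taking $l$ to be a small multiple of $m$ yields $\|T_\fr\|_{2\to2}\lesssim2^{-cm}$.

Put $\tilde T_\fr=T_\fr^{L_1}$. It obeys the same bound. The sets $E_\fr$ are disjoint and the $I_\fr$ have overlap at most $N$, so
\[
\Big\|\sum_\fr(T_\fr-\tilde T_\fr)\Big\|_{2\to2}\lesssim N^{1/2}2^{-cL_1}\le2^{-m}.
\]

\emph{Two trees.} Put $\Gamma_\fr=|\tilde T_\fr^*g|+M(g\1_{E_\fr})$. We claim that, for $\fr\ne\fr'$,
\begin{equation}\label{two}
|\langle\tilde T_\fr^*g,\tilde T_{\fr'}^*g\rangle|\lesssim N^{-2}\int_{I_\fr\cap I_{\fr'}}\Gamma_\fr\Gamma_{\fr'} .
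\end{equation}
Given this, $\|\sum_\fr\tilde T_\fr^*g\|_2^2\lesssim(2^{-cm}+N^{-1})\sum_\fr\|g\1_{E_\fr}\|_2^2$, which proves the proposition.

Write $\tilde T_\fr^*g=e(\phi_\fr)h$, $\tilde T_{\fr'}^*g=e(\phi_{\fr'})h'$ and $\psi=\phi_\fr-\phi_{\fr'}$. The functions $h,h'$ are supported in $I_\fr,I_{\fr'}$, so we may assume $I_{\fr'}\subset I_\fr$. Call $(x,s)$ \emph{active} if $x\in E_\fr\cup E_{\fr'}$ and $a(x)\le s\le b(x)$. Partition $I_{\fr'}$ into the maximal boxes $J$ with the following two properties:
\begin{itemize}
\item $s(J)\le s(\fr')-2L_2$;
\item $J$ meets no ball $B(x,s+C)$ with $(x,s)$ active and $s\le s(J)+L_2$.
\end{itemize}
By \eqref{holder}, the oscillation of $h$ on $J$ is $O(2^{CL_1-cL_2}\inf_JM(g\1_{E_\fr}))$, and similarly for $h'$.

Suppose that $h'$ does not vanish on $J$. Then $J$ meets $B(x_0,s_0+C)$ for an active pair with $x_0\in E_{\fr'}$ and $s_0\le s(\fr')-L_3$. We claim that some active pair $(x,s)$ satisfies
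\[
x\in I_{\fr'},\qquad s\le s(J)+2L_2,\qquad x\in B(y,s(J)+2L_2+C)\ \text{ for }y\in J .
\]
If $s(J)=s(\fr')-2L_2$, take $(x_0,s_0)$. Otherwise take a pair that disqualifies the parent of $J$. Its point $x$ lies in $B(x_0,s(\fr')-L_2+C)$, which is contained in $I_{\fr'}$ because $x_0\in G_2$. This proves the claim.

The box $J_{s-L_3}(x)$ lies in both root boxes, and it carries a tile of class $j$ with root $\fr$ or $\fr'$. So \eqref{sep} applies to it, and \eqref{norm2} gives $\|\psi\|_J\gtrsim2^{cL_3-CL_2}$. By Lemma \ref{vdc}, $|\int_Je(\psi)|\le N^{-2}|J|$. Together with the oscillation bounds, this gives
\[
\Big|\int_Je(\psi)h\overline{h'}\Big|\lesssim N^{-2}\int_J\Gamma_\fr\Gamma_{\fr'} .
\]
Summing over $J$ proves \eqref{two}.
\end{proof}

The two propositions yield $\|\1_{G_2}T^{(m)}\|_{p\to p}\lesssim_pm^{-1}$. Let $G'$ be the intersection of the sets $G_2$ over all $m\in\{1,2,4,\dots\}$. Then \eqref{goal} follows from \eqref{exc}. This proves Theorem \ref{C}, given Theorem \ref{single}.

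\section{The proof of Theorem \ref{single}}\label{osc}

By the triangle inequality we may assume that $\chi$ is supported in one component $\Omega$. All spatial variables stay in a fixed ball. Operator norms are taken on $L^2$.

\subsection{Conventions; the level set theorem}

In this section and the next, $\ell\ge2$ is a parameter, and $Q$ denotes a quantity that is at most $\exp(\ell^C)$. It may grow from one occurrence to the next. The exponent $C$ depends only on $\gamma$, $V$, the integer parameters of the statement in question, and the exponents in earlier occurrences of $Q$.

A set is \emph{large} if its measure is at least $1/Q$. When a variable is confined to a small cube or interval, we normalize its measure. We use two devices repeatedly.
\begin{itemize}
\item \emph{Popularity.} In a large set of pairs $(x,y)$, call $x$ \emph{popular} if its section is large. With a suitable threshold, the popular $x$ account for at least half of the set.
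\item \emph{Duplication.} If a set of pairs $(x,y)$ is large, then by H\"older's inequality so is the set of $(x_1,\dots,x_j,y)$ such that every $(x_i,y)$ belongs to it.
\end{itemize}
All selections below can be made from countable sets, after rounding if necessary, and so can be made measurably.

Let $\cU$ be the space of polynomial vector fields $u$ on $\R^n$ of degree less than $D$ such that, for every $x$, the function $t\mapsto u(x-\gamma(t))\cdot v(t)$ on $\Omega$ belongs to $V$. Let $R_xu\in V$ be defined by
\[
(R_xu)\dot{}\,(t)=u(x-\gamma(t))\cdot v(t).
\]
Thus $R_xu(t)$ is the line integral of $u$ from $x-\gamma(t)$ to $x$ along the curve $x-\gamma(t_\tau)$, $\tau\le0$. The map $u\mapsto Ru$ is injective. We regard $u$ as a one-form. If $du=0$, then $u=\nabla\phi$ and $R_xu=R_x\phi$ on $\Omega$, so $\phi\in\cQ$. This is where (A2) is used.

\begin{theorem}[Level set theorem]\label{rigid}
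There are $D$ and $C'$, depending only on $\gamma$ and $V$, with the following property. Let $\nu$ be a sufficiently large integer. Let $F:X\to V$ and $U:\R^n\to\R^n$ be bounded by $Q$, and suppose that
\begin{equation}\label{eqn}
|U(x-\gamma(t))\cdot v(t)-F_x(t)|\le r^\nu
\end{equation}
on a large subset of $X\times\A$. If $0<r\le\exp(-\ell^C)$ with $C$ sufficiently large, then there is $u\in\cU$ such that
\[
\|F_x-(R_xu)\dot{}\,\|\le r^{\nu-C'}
\]
on a subset of $X$ of measure at least $r^{n+1}$.
\end{theorem}

We prove this in Section \ref{level} and assume it for now.

\subsection{Transport along a vector field}

For $\lambda\ge1$, say that $X$ has \emph{type $\lambda$} if some $u\in\cU$ satisfies
\[
\|du\|\le\lambda^2,\qquad\|P_x-R_xu\|\le\lambda\quad(x\in X).
\]
Given such a $u$, put $P'=P-Ru$ and
\[
W_zf(y)=e\Big(\int_{y-z}^yu\Big)f(y-z),\qquad S_\rho=\int W_{\rho z}\,\varphi(z)\,dz,
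\]
where the line integral is taken along the segment. By Stokes' theorem, at the point $y$,
\begin{align}
W_zW_{z'}&=e\big(O(\|du\||z||z'|)\big)W_{z+z'},\label{st1}\\
W_zW_{z'}&=e\big(\pm du_y(z,z')+O(\lambda^2(|z|+|z'|)^3)\big)W_{z'}W_z .\label{st2}
\end{align}
Put $z(t,\tau)=\gamma(t_\tau)-\gamma(t)$. A short arc and its chord bound an area $O(|\tau|^3)$, so
\begin{equation}\label{st3}
f(x-\gamma(t_\tau))\,e(R_xu(t_\tau))=e\big(R_xu(t)+O(\lambda^2|\tau|^3)\big)\,W_{z(t,\tau)}f(x-\gamma(t)).
\end{equation}

\begin{lemma}\label{band}
If $X$ has type $\lambda$ and $\rho\le1/\lambda$, then $\|T_X(1-S_\rho)\|\lesssim(\lambda\rho)^c$.
\end{lemma}

\begin{proof}
Put $\kappa=(\lambda\rho)^{1/2}$ and $\rho_1=\kappa/\lambda$. In the definition of $T_X$, substitute $t_\tau$ for $t$ and average over $|\tau|\le\rho_1$. On this range $P'_x$ and $\chi$ vary by $O(\kappa)$. Let $A_t$ be the average of $W_{z(t,\tau)}$ over $|\tau|\le\rho_1$. By \eqref{st3},
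\[
\|T_Xg\|_2^2\lesssim\int_\A\|A_tg\|_2^2\,dt+\kappa^2\|g\|_2^2 .
\]
The operator $A_t(1-S_\rho)$ acts at distance $O(\rho_1)$, so it suffices to consider one cube of side $O(\rho_1)$. Let $\Theta(y)$ be the integral of $u$ from the centre of the cube to $y$. On the cube, $\int_{y'}^yu=\Theta(y)-\Theta(y')+O(\kappa^2)$. So, up to an error of norm $O(\kappa^2)$, the operator is conjugate by $e(\Theta)$ to a convolution with multiplier
\[
m_t(\xi)=(1-\hat\varphi(\rho\xi))\,\frac1{2\rho_1}\int_{-\rho_1}^{\rho_1}e(-\xi\cdot z(t,\tau))\,d\tau .
\]
By Lemma \ref{arc}, $\int_\A|m_t(\xi)|^2dt\lesssim\min(\rho|\xi|,(\rho_1|\xi|)^{-c})$. Since $\rho=\kappa\rho_1$, this is bounded by a positive power of $\kappa$.
\end{proof}

\begin{lemma}\label{orth}
Let $X_1,X_2$ have type $\lambda$, with vector fields $u_1,u_2$. If $\Lambda\ge1$ and $\|u_1-u_2\|\ge\lambda\Lambda^2$, then $\|T_{X_1}T_{X_2}^*\|\lesssim\Lambda^{-c}$.
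\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is large. Let $\rho=1/(\lambda\Lambda)$, and let $S_1,S_2$ be the corresponding operators $S_\rho$. By Lemma \ref{band}, it suffices to bound $T_{X_1}S_1S_2^*$.

The set $Y$ on which $|u_1-u_2|\le\lambda\Lambda^{3/2}$ has measure $O(\Lambda^{-c})$ in our fixed ball. By \eqref{small}, it remains to bound $\1_{Y^c}S_1S_2^*$. The kernel of this operator at $(y,y')$ is an integral over $|y''-y|\le\rho$, with the polynomial phase
\[
\int_{y''}^yu_1-\int_{y''}^{y'}u_2 .
\]
At $y''=y$ its gradient is $(u_2-u_1)(y)+O(\lambda^2\rho)$, which has size $\gtrsim\Lambda^{1/2}/\rho$. By Lemma \ref{vdc}, the kernel is $O(\rho^{-n}\Lambda^{-c})$. It is supported in $|y-y'|\le2\rho$, and Schur's test finishes the proof.
\end{proof}

\subsection{Improving the type}

\begin{proposition}\label{step}
For every $C_*\ge1$ there are $\eps,c_*>0$ such that the following holds for all large $\lambda$. If $X$ has type $\lambda$ and $\|T_X\|\ge\exp(-(\log\lambda)^{c_*})$, then $X$ has a subset of type $\lambda^{1-C_*\eps}$ and of measure at least $\lambda^{-\eps}$.
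\end{proposition}

\begin{proof}
Put $\ell=(\log\lambda)^{c_*}$. We choose $c_*$ last, so small that every $Q$ below is $\lambda^{o(1)}$. Let $0<\eps_1\le1/10$ be a constant, fixed in Step 3.

\emph{Step 1: a regular input.} Take $f$ with $\|f\|_2=1$ and $\|T_Xf\|_2\ge1/Q$, supported in a fixed ball. By \eqref{small}, we may discard the set where $|f|>Q$, and then divide by $Q$. By Lemma \ref{band}, we may next replace $f$ by $S_{1/(Q\lambda)}f$. Using \eqref{st1}, we arrive at
\begin{equation}\label{reg}
\|T_Xf\|_2\ge1/Q,\qquad|f|\le1,\qquad|W_zf-f|\le Q\lambda|z|\quad(|z|\le 1).
\end{equation}

\emph{Step 2: linearization.} Let $1/\lambda\le\rho\le\lambda^{-1+\eps_1}$. Let $\psi$ be an even smooth probability density on $[-1,1]$, and put
\[
A_{t,a}f=\int\psi(\sigma)\,e(a\rho\sigma)\,W_{\rho\sigma v(t)}f\,d\sigma .
\]
Substitute $t_{\rho\sigma}$ for $t$ in $T_X$, and average against $\psi$. Use \eqref{st3}, and expand $z(t,\tau)$ and $P'_x(t_\tau)$ to first order in $\tau$. By \eqref{st1} and \eqref{reg}, the errors are $O(\rho+Q\lambda\rho^2+\lambda^2\rho^3)=O(\lambda^{-1/2})$. With a smooth cutoff $\chi_1\ge0$ on $\A$, we obtain
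\begin{equation}\label{lin}
\int_X\int|A_{t,\dot P'_x(t)}f(x-\gamma(t))|^2\chi_1(t)\,dt\,dx\ge1/Q .
\end{equation}

\emph{Step 3: smoothing.} Let $\zeta$ be any probability density supported in $|z|\le\lambda^{-1/2}$, and put
\[
\mathcal E(y,t,a)=\int|A_{t,a}f(y-z)|^2\zeta(z)\,dz .
\]
We claim that
\begin{equation}\label{smooth}
\int_X\int_\A\mathcal E(x-\gamma(t),t,\dot P'_x(t))\,dt\,dx\ge1/Q .
\end{equation}
For $w\in V$ with $\|w\|\lesssim\lambda$, put $g_w(y,t)=|A_{t,w(t)}f(y)|^2$. This function is bounded and has bounded support in $y$. By \eqref{st1} and \eqref{reg}, it is Lipschitz in $(t,w/\lambda)$ with constant $O(\lambda^{3\eps_1})$.

Take a smooth partition of unity in $t$ at scale $\lambda^{-c_1}$, and freeze the second argument of $g_w$ on each piece. Lemma \ref{vdc} and Plancherel's theorem give
\[
\Big\|\int(g_w-\zeta*g_w)(x-\gamma(t),t)\chi_1(t)\,dt\Big\|_{L^2(dx)}\lesssim\lambda^{3\eps_1-c_1}+\lambda^{Cc_1-c}.
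\]
Choose $c_1$ small and require $\eps_1\le c_1/6$. The right side is then $O(\lambda^{-c_2})$, with $c_2$ independent of $\eps_1$.

Now round $\dot P'_x/\lambda$ to a net of spacing $\lambda^{-4\eps_1}$, at a cost $O(\lambda^{-\eps_1})$. The net has $O(\lambda^{4\eps_1\dim V})$ points, and we sum the last estimate over all of them. If $8\eps_1\dim V<c_2$, the total error is a negative power of $\lambda$. So \eqref{lin} implies \eqref{smooth}.

\emph{Step 4: the curl is smaller than assumed.} Take $\rho=\lambda^{-1+\eps_1}$. Let $\zeta$ be uniform on the ball of radius $\rho_2=\eta/(Q\lambda)$, with $Q$ as in \eqref{reg}. By \eqref{st2} and \eqref{reg}, for $|z|\le\rho_2$,
\[
|A_{t,a}f(y-z)|=|W_zA_{t,a}f(y)|=|A_{t,\,a\pm du_y(z,v(t))}f(y)|+O(\eta+\lambda^{-1/2}).
\]
Plancherel's theorem in $\sigma$ gives $\int|A_{t,a}f(y)|^2da\lesssim1/\rho$. Averaging in $z$, we find, uniformly in $a$,
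\[
\mathcal E(y,t,a)\lesssim\eta+\lambda^{-1/2}+\min\Big(1,\frac1{\rho\rho_2|du_y(\cdot,v(t))|}\Big).
\]
Choose $\eta$ to be a small multiple of the right side of \eqref{smooth}. Integration in $(y,t)$ and Lemma \ref{vdc} give $1/Q\le(\rho\rho_2\|du\|)^{-c}$. That is,
\begin{equation}\label{curl}
\|du\|\le Q\lambda^{2-\eps_1}.
\end{equation}

\emph{Step 5: a frequency function.} Now take $\rho=\lambda^{-1+\eps_1/8}$ and $\rho_3=\lambda^{-1+\eps_1/4}$. Let $\zeta=\beta^2$, where $\beta$ is an $L^2$-normalized smooth bump at scale $\rho_3$. Put $f_y(z)=\beta(z)W_zf(y)$, so that $\|f_y\|_2\le1$. By \eqref{st1} and \eqref{curl},
\[
\beta(z)W_zA_{t,a}f(y)=\int\psi(\sigma)e(a\rho\sigma)f_y(z+\rho\sigma v(t))\,d\sigma,
\]
up to an error of size $O(\|du\|\rho_3^2+\rho/\rho_3)$ in $L^2(dz)$. Therefore
\[
\mathcal E(y,t,a)=\int|\hat f_y(-\xi)|^2\,|\hat\psi(\rho(\xi\cdot v(t)-a))|^2\,d\xi+O(\lambda^{-\eps_1/8}).
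\]
Insert this in \eqref{smooth}, and change variables to $y=x-\gamma(t)$. For each $y$, choose $\xi=\lambda U(y)$ so that the integral in $t$ is at least half of its supremum over $\xi$. Since $\hat\psi$ decays,
\[
|U(x-\gamma(t))\cdot v(t)-\lambda^{-1}\dot P'_x(t)|\le Q/(\lambda\rho)\le\lambda^{-\eps_1/10}
\]
on a large subset of $X\times\A$. By Lemma \ref{vdc}, $|U(y)|\le Q$ for popular $y$. We discard the other $y$.

\emph{Step 6: conclusion.} Take $\nu\ge C'+1+C_*(n+1)$, and define $r$ and $\eps$ by
\[
r^\nu=\lambda^{-\eps_1/10},\qquad r^{n+1}=\lambda^{-\eps}.
\]
Theorem \ref{rigid} gives $u'\in\cU$ such that
\[
\|P_x-R_x(u+\lambda u')\|\lesssim\lambda r^{\nu-C'}\le r\lambda^{1-C_*\eps}
\]
on a subset of $X$ of measure at least $\lambda^{-\eps}$. On that subset $Ru'$ is bounded. So Lemma \ref{vdc} gives $\|u'\|\lesssim r^{-C}\le\lambda^{1/2}$, if $\nu$ is large. Since $C_*\eps\le\eps_1/10$, the bound \eqref{curl} yields $\|d(u+\lambda u')\|\le\lambda^{2(1-C_*\eps)}$. The subset has the required type.
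\end{proof}

\subsection{The iteration}

Let $a(\lambda)$ be the supremum of $\|T_{X'}\|$ over all $X'\subset X$ of type $\lambda$. Fix a large $C_*$. We claim that, for large $\lambda$,
\begin{equation}\label{rec}
a(\lambda)\le a(\lambda^{1-\eps})+\exp(-(\log\lambda)^{c_*})+O(\lambda^{-\eps}).
\end{equation}
Let $X'$ have type $\lambda$. Repeated use of Proposition \ref{step} splits it into a set $X_0$ with $\|T_{X_0}\|\le\exp(-(\log\lambda)^{c_*})$ and at most $\lambda^\eps$ sets $X_i$ of type $\lambda^{1-C_*\eps}$. Let $u_i$ be the vector field of $X_i$.

Join $i$ and $j$ if $\|u_i-u_j\|<\lambda^{1-C_*\eps/2}$. If $C_*\ge6$, the union of the sets $X_i$ over a connected component has type $\lambda^{1-\eps}$. For $i,j$ in different components, Lemma \ref{orth} gives
\[
\|T_{X_i}T_{X_j}^*\|\lesssim\lambda^{-cC_*\eps/4}\le\lambda^{-4\eps},
\]
provided $C_*$ is large. So $T_{X'\setminus X_0}T_{X'\setminus X_0}^*$ is block diagonal, with one block for each component, up to an error of norm $O(\lambda^{-2\eps})$. This proves \eqref{rec}.

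We may assume that $m$ is large. Since $P$ is bounded, $X$ has type $\lambda$ for some $\lambda$, with $u=0$. Iterate \eqref{rec} until $\lambda<2^{m/4}$. The values of $\log\lambda$ form a geometric progression, so the errors sum to $O(\exp(-m^c))$.

Finally, let $X'$ have type $\lambda<2^{m/4}$. Since $\cU$ is finite-dimensional, its vector field $u$ lies within $O(\lambda^2)$ of a closed element of $\cU$. That element is $\nabla\phi$ with $\phi\in\cQ$. Then $\|P_x-R_x\phi\|<2^m$ on $X'$, so $|X'|\le2^{-m}$ by hypothesis. By \eqref{small}, $a(\lambda)\lesssim2^{-cm}$. This proves Theorem \ref{single}, given Theorem \ref{rigid}.

\section{Level set analysis}\label{level}

We first solve a model problem on straight lines. We then pass to curves in Section \ref{curved}.

\subsection{The model problem}

Until Section \ref{curved}, let $v:\A\to\R^n$ and $\theta:\A\to\R^d$ be any bounded measurable maps such that, for unit vectors $\xi$ and $w$,
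\begin{equation}\label{nc}
|\{t:|\xi\cdot v(t)|\le\eps\}|+|\{t:|w\cdot\theta(t)|\le\eps\}|\lesssim\eps^c .
\end{equation}
This property is preserved when $v$ or $\theta$ is projected to a subspace.

Write $a\approx b$ for $|a-b|\le Q$. A \emph{polynomial} will mean a polynomial of bounded degree, with no restriction on its coefficients. The bound on the degree depends only on $n$, $d$ and the degrees in the hypotheses. By Lemma \ref{vdc}, a polynomial that is $\approx0$ on a large set has all its coefficients $\approx0$.

\begin{definition}
A \emph{system} $(F,G)$ consists of a large set $G$ of pairs $(x,t)$, with $x$ in a bounded subset of $\R^n$, and an $\R^d$-valued function $F$ such that
\[
F(x)\cdot\theta(t)\approx b(x,t)\qquad\text{on }G .
\]
Here $b(\cdot,t)$ is required to be a polynomial on each line parallel to $v(t)$. The system is \emph{tame} if there is a polynomial $p$ such that $F(x)\approx p(x)$ on a large subset of $G$.
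\end{definition}

Subtracting a polynomial from $F$ gives a new system. So does taking the difference $\Delta_h(F,G)$, provided its set is large. This difference consists of the function $F(x+h)-F(x)$ and the set of $(x,t)\in G$ with $(x+h,t)\in G$.

\begin{theorem}\label{flat}
Every system is tame.
\end{theorem}

We use the following results. In the first three, $A$ is a finite subset of a lattice and $\mathsf K\ge2$.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers \cite{Go,TV}.) If $a_1+a_2=a_3+a_4$ has at least $|A|^3/\mathsf K$ solutions in $A$, then some $A'\subset A$ has $|A'|\ge\mathsf K^{-C}|A|$ and $|A'+A'|\le\mathsf K^C|A'|$.
\item (Pl\"unnecke--Ruzsa \cite{TV}.) If $|A+A|\le\mathsf K|A|$, then $|iA-jA|\le\mathsf K^{i+j}|A|$. Here $jA$ is the $j$-fold sumset.
\item (Sanders \cite[Theorem 1.1]{Sa}.) If $|A+A|\le\mathsf K|A|$, then $2A-2A$ contains a proper symmetric generalized arithmetic progression of rank $O(\log^6\mathsf K)$ and of size at least $\exp(-O(\log^7\mathsf K))|A|$.
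\item (Kneser \cite{Kn}.) Nonempty compact subsets of a circle satisfy $|S+S'|\ge\min(1,|S|+|S'|)$ in normalized measure. If $|S|+|S'|>1$, then $S+S'$ is the whole circle.
\end{itemize}

\subsection{The additive case}

\begin{lemma}\label{add}
Let $(F,G)$ be a system, and let $X$ be a set of points that are popular in $G$. Suppose that, for a large set of $(x,y)$,
\[
x+y\in X,\qquad F(x+y)\approx F_1(x)+F_2(y)+q(x,y),
\]
where $F_1,F_2$ are measurable and $q$ is a polynomial. Then there is a polynomial $p$ such that $F\approx p$ on a large subset of $X$.
\end{lemma}

\begin{proof}
\emph{Step 1: removal of $q$.} Duplicate $x$ while keeping $x+y$ fixed. For a large set of $(x,x',z)$, the hypothesis then holds at both $(x,x'+z)$ and $(x',x+z)$. There
\[
q(x,x'+z)-q(x',x+z)
\]
is $\approx$ a function of $(x,z)$ plus a function of $(x',z)$. Duplicating $x$ and $x'$ shows that its mixed second difference in $(x,x')$ is $\approx0$ on a large set, and hence coefficientwise.

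By linear algebra, after changing the coefficients of $q$ by at most $Q$, we may assume that this mixed difference vanishes. For each scalar component of $q$, the matrix $H=\nabla_x\nabla_yq$ then satisfies
\[
H(x,x'+z)=H(x',x+z)^{\mathsf T}.
\]
So $H$ is symmetric and depends only on $x+y$. Its derivative is then a fully symmetric tensor, so $H=\nabla^2p(x+y)$ for a polynomial $p$. Thus $q=p(x+y)+p_1(x)+p_2(y)$. Subtracting $p$ from $F$, we may assume that $q=0$.

\emph{Step 2: a set of polynomial growth.} Round $F,F_1,F_2$ to lattice values. For a large integer $N$, they agree outside a set of arbitrarily small measure with functions that are constant on the cubes of a grid of side $1/N$. Keep only those cubes in which $X$ and this agreement for $F$ occupy at least half of the volume. Let $A\subset\Z^{n+d}$ be the graph of the discretized $F$ over these cubes, with $x$ rescaled by $N$. Then $|A|\lesssim N^n$.

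Pigeonhole the error in the hypothesis and apply Cauchy--Schwarz twice. This shows that $A$ has at least $N^{3n}/Q$ additive quadruples. The first three results above give $A'\subset A$ and a progression $\mathcal M\subset2A'-2A'$ of rank at most $\ell^C$, such that
\[
|A'|,|\mathcal M|\ge N^n/Q,\qquad|A'+\mathcal M|\le QN^n .
\]
Some translate of $\mathcal M$ therefore contains at least $N^n/Q$ points of $A'$.

Put $\Sigma=\mathcal M+[-1,1]^{n+d}$. We have found a large set $X'\subset X$ such that $\{(Nx,F(x)):x\in X'\}$ lies in a translate of $\Sigma$. For $j\le Q$, the Lebesgue measure of $j\Sigma$ is at most $j^{\ell^C}QN^n\le QN^n$. Put
\[
\Lambda_j=\{w\in\R^d:(0,w)\in j\Sigma\}.
\]
Thicken the graph over $X'$ vertically by $1/2$, and translate it by a $1$-separated subset of $\Lambda_j$. The translates are disjoint, have measure at least $N^n/Q$, and lie in one translate of $(j+2)\Sigma$. Hence
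\begin{equation}\label{fibre}
\Lambda_j\text{ is covered by $Q$ unit balls whenever }j\le Q .
\end{equation}

\emph{Step 3: full segments.} The points of $X'$ are popular. So, for a large set of $t$, there are $x_0$, a large compact set $S\subset[0,1]$ and a polynomial $b$ such that
\[
x_0+\tau v(t)\in X',\qquad F(x_0+\tau v(t))\cdot\theta(t)\approx b(\tau)\qquad(\tau\in S).
\]
Consider the quadruples in $S$ with $\tau_1+\tau_2=\tau_3+\tau_4$. For them, $b(\tau_1)+b(\tau_2)-b(\tau_3)-b(\tau_4)$ is $\approx$ an element of $\Lambda_4\cdot\theta(t)$. By \eqref{fibre}, this polynomial in $(\tau_1,\tau_2,\tau_3)$ is $\approx$ a constant on a large set, and hence on all of $[0,1]^3$. So $b$ is $\approx$ an affine function. Let $\beta$ be its slope.

Choose $a\in S-S$ with $a\ge|S|$. The image of $S$ in $\R/a\Z$ has normalized measure at least $|S|/2$. By Kneser's theorem, a sumset of at most $Q$ copies of $S-S$ covers this circle. Adding multiples of $a$, we get $j(S-S)\supset[0,1]$ for some $j\le Q$. Hence for \emph{every} $\tau\in[0,1]$ there is $w(\tau)$ with
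\[
(N\tau v(t),w(\tau))\in2j\Sigma,\qquad w(\tau)\cdot\theta(t)\approx\beta\tau .
\]
The bounds here, and the integer $j$, can be taken independent of $t$.

The vector $w(\tau+\tau')-w(\tau)-w(\tau')$ lies in $\Lambda_{6j}$, and its product with $\theta(t)$ is $\approx0$. Apply \eqref{nc} to the centres of the balls in \eqref{fibre}. After discarding at most half of our $t$, every vector in $\Lambda_{6j}$ whose product with $\theta(t)$ obeys this bound is itself $\approx0$, with a larger $Q$. Thus
\[
w(\tau+\tau')\approx w(\tau)+w(\tau')\qquad(\tau,\tau',\tau+\tau'\in[0,1]).
\]
Put $\tilde w(\tau)=w(\tau)-\tau w(1)$. This function is bounded, since $\Sigma$ is. It satisfies $2\tilde w(\tau)\approx\tilde w(2\tau)$ for $\tau\le1/2$, and $\tilde w(\tau)\approx-\tilde w(1-\tau)$. Taking suprema gives $\tilde w\approx0$. So, for some $j'\le Q$,
\[
\tau\,(Nv(t),w(1))\in j'\Sigma\qquad(|\tau|\le1).
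\]

\emph{Step 4: a linear map.} By \eqref{nc}, we can choose $n$ such values $t_i$ with $|\det(v(t_i))_i|\ge1/Q$. Adding the corresponding segments gives a linear map $L$ and an integer $j''\le Q$ such that $(Nx,Lx)\in j''\Sigma$ for all $x\in X'-X'$. So the values of $F-L$ on $X'$ lie in a translate of $\Lambda_{j''+2}$. By \eqref{fibre}, $F-L$ is $\approx$ a constant on a large subset of $X'$.
\end{proof}

\subsection{Integration of differences}

\begin{lemma}\label{integ}
If $\Delta_h(F,G)$ is a tame system for a large set of $h\in\R^n$, then $(F,G)$ is tame.
\end{lemma}

\begin{proof}
There is a large set $Z$ of triples $(x,h,t)$ such that $(x,t),(x+h,t)\in G$ and
\begin{equation}\label{ph}
F(x+h)-F(x)\approx p_h(x)=\sum_\beta c_\beta(h)x^\beta .
\end{equation}
We may assume that each pair $(h,t)$ occurring in $Z$ has a large section.

Duplicate $x$ as many times as there are monomials. We find points $x_i$, with interpolation determinant at least $1/Q$, and a large set $G'$ of pairs $(h,t)$ such that $(x_i,h,t)\in Z$ for all $i$. On $G'$, each $c_\beta(h)$ is $\approx$ a fixed linear combination of the vectors $F(x_i+h)-F(x_i)$, with coefficients at most $Q$. Also
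\[
(F(x_i+h)-F(x_i))\cdot\theta(t)\approx b(x_i+h,t)-b(x_i,t).
\]
Thus each $(c_\beta,G')$ is a system. Let $H$ be the set of $h$ that are popular in $G'$.

We show, by descending induction on $|\beta|$, that $c_\beta$ is $\approx$ a polynomial on $H$, after $H$ is replaced by a large subset. Suppose that this is known for the coefficients of higher degree. The pairs $(x,x+h)$ with $h\in H$ that satisfy \eqref{ph} form a large set. Duplicate both endpoints and take the alternating sum. We get
\[
p_h(x)-p_{h-a}(x+a)-p_{h'}(x)+p_{h'-a}(x+a)\approx0
\]
for a large set of $(x,h,h',a)$ with $h,h-a,h',h'-a\in H$. For popular $(h,h',a)$, every coefficient of this polynomial in $x$ is $\approx0$. The coefficient of $x^\beta$ gives
\[
c_\beta(h)\approx c_\beta(h-a)+\big(c_\beta(h')-c_\beta(h'-a)\big)+q(h,h',a),
\]
where $q$ is a polynomial, by the inductive hypothesis. Fix a popular $h'$ and apply Lemma \ref{add} in the variables $h-a$ and $a$. This completes the induction.

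Now $p_h(x)$ is $\approx$ a polynomial in $(x,h)$ on a large subset of $Z$. Fix a popular $x$. Then \eqref{ph} shows that $F(x+h)$ is $\approx$ a polynomial in $h$, for a large set of pairs $(x+h,t)\in G$.
\end{proof}

\subsection{Proof of Theorem \ref{flat}}

We use induction on $n+d$. There is nothing to prove if $n=0$ or $d=0$.

\emph{Claim.} Let $v_1$ be a unit vector. If $\Delta_{\tau v_1}(F,G)$ is a tame system for a large set of $\tau$, then $(F,G)$ is tame.

We have $F(x+\tau v_1)-F(x)\approx p_\tau(x)$ and $(x,t)\in G$ for a large set of $(x,\tau,t)$. Let $j$ exceed the degree of the polynomials $p_\tau$, and take $j$ differences in $x$. By Cauchy--Schwarz, for a large set of $(h_1,\dots,h_j)$ the system
\[
(F',G')=\Delta_{h_1}\cdots\Delta_{h_j}(F,G)
\]
satisfies $F'(x+\tau v_1)\approx F'(x)$ and $(x,t)\in G'$ for a large set of $(x,\tau,t)$. By $j$ applications of Lemma \ref{integ}, it suffices to show that each such $(F',G')$ is tame.

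Write $x=(s,y)\in\R v_1\oplus v_1^\perp$, and fix a popular value of $s+\tau$. Then $F'(s,y)\approx F_0(y)$ on a large set $G''\subset G'$. If $n=1$, we are done. Otherwise, we may assume that each $(y,t)$ occurring in $G''$ has a large section in $s$. By \eqref{nc}, we may also assume that the projection $v_0(t)$ of $v(t)$ to $v_1^\perp$ has length at least $1/Q$.

For each $t$, choose a linear form $\zeta_t$ on $v_1^\perp$, of norm at most $Q$, whose graph contains $v(t)$. The graphs $s=\zeta_t(y)+s_t$ are ruled by lines parallel to $v(t)$. By averaging, we can choose the constants $s_t$ so that
\[
G_0=\{(y,t):((\zeta_t(y)+s_t,y),t)\in G''\}
\]
is large. Then $(F_0,G_0)$ is a system on $v_1^\perp$, with directions $v_0(t)$. It is tame by induction. Each point of $G_0$ has a large section in $G''$, so $(F',G')$ is tame. This proves the claim.

Now let $(F,G)$ be any system. By duplication and \eqref{nc}, there is $t_1$ with $|v(t_1)|,|\theta(t_1)|\ge1/Q$ such that
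\[
G_1=\{(x,t)\in G:(x,t_1)\in G\}
\]
is large. Put $v_1=v(t_1)/|v(t_1)|$, and let $j$ exceed the degree of $b$ on lines. By Cauchy--Schwarz, $\Delta_{\tau_1v_1}\cdots\Delta_{\tau_jv_1}(F,G_1)$ is a system for a large set of $(\tau_1,\dots,\tau_j)$. These differences annihilate $b(\cdot,t_1)$. So, on its set, the function of this system is $\approx$ its projection to $\theta(t_1)^\perp$. By induction the system is tame. Applying the claim $j$ times shows that $(F,G_1)$ is tame, and hence so is $(F,G)$. \qed

\subsection{Proof of Theorem \ref{rigid}}\label{curved}

We return to $v=\dot\gamma$. Identify $V$ with $\R^d$, and let $\theta(t)$ be evaluation at $t$. Then \eqref{nc} holds by Lemma \ref{vdc}. By the hypothesis on $r$, each $Q$ below is smaller than any fixed power of $1/r$ that we need. Degrees of polynomials may now depend on $\nu$. The constants in the exponents of $r$ will not.

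Choose a cube $\Box$ of side $r$ such that \eqref{eqn} holds on a large set $G\subset\Box\times\A$. The flow
\[
\Phi_\tau(x,t)=(x+\gamma(t_\tau)-\gamma(t),\,t_\tau)
\]
preserves $x-\gamma(t)$ and the measure $dx\,dt/|t|^k$. Let $r'\le r$, and cut the orbits into segments of length $r'$. By popularity, outside an arbitrarily small proportion of $G$, each $(x,t)\in G$ has a large set of $\sigma\in[-1,1]$ with $\Phi_{r'\sigma}(x,t)\in G$. We write $\Phi_{r\sigma}(x,t)=(x(\sigma),t_{r\sigma})$.

\subsubsection{Approximation by a polynomial}

We claim that, after $G$ is replaced by a large subset, there is a polynomial $p$, bounded by $Q$ on $\Box$, such that
\begin{equation}\label{approx}
\|F_x-p_x\|\le r^{\nu-1}\qquad\text{for }(x,t)\in G .
\end{equation}
Start with $p=0$. Suppose that $\|F-p\|\le\omega$ on $G$, where $r^{\nu-1}\le\omega\le Q$. It suffices to improve $\omega$ to $\omega r^c$, with $c$ independent of $\nu$ and of the degree of $p$. Then $O(\nu)$ repetitions give \eqref{approx}.

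Put $\tilde F=(F-p)/\omega$. We may assume that every $x$ occurring in $G$ is popular. Let $X_0$ be the set of these $x$. Consider
\begin{equation}\label{defect}
\sigma\longmapsto U(x-\gamma(t))\cdot v(t_{r\sigma})-p_{x(\sigma)}(t_{r\sigma}),\qquad|\sigma|\le1 .
\end{equation}
Replace $\gamma$, $v$ and a basis of $V$ by their Taylor polynomials of order $\nu+2$ along the ray. This shows that \eqref{defect} is within $r^\nu$ of a polynomial in $\sigma$, in the $C^n$ norm. By \eqref{eqn}, there are therefore polynomials $b_{x,t}$ such that
\begin{equation}\label{along}
\tilde F_{x(\sigma)}(t)=b_{x,t}(\sigma)+O(r)\qquad\text{whenever }\Phi_{r\sigma}(x,t)\in G .
\end{equation}
For most $(x,t)\in G$ this holds on a large set of $\sigma$, and then the coefficients of $b_{x,t}$ are at most $Q$.

\emph{Local constancy.} By \eqref{along}, there is a large set of $(x,t,\sigma)$ with $|\sigma|\le r^{1/4}$ on which
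\[
x,x(\sigma)\in X_0,\qquad|(\tilde F_x-\tilde F_{x(\sigma)})(t)|\le Qr^{1/4}.
\]
Let $\kappa=r^{c_3}$, with $c_3\le1/8$ small. Partition $X_0$ into $O(\kappa^{-d})$ sets $X_w$ on which $\|\tilde F-w\|\le\kappa$. Writing $\mathbb E$ for normalized integrals, we have
\[
\sum_{w,w'}\mathbb E_{x,t,\sigma}\ \1_{X_w}(x)\,\1_{X_{w'}}(x(\sigma))\,\1_{\{|(w-w')(t)|\le C\kappa\}}\ge1/Q .
\]
Let $\mu_w$ be the mollification of $\1_{X_w}$ at scale $r^{3/2}$. The arcs have parameter length $r^{5/4}$. By Lemma \ref{arc} and Plancherel's theorem, replacing both indicators by their mollifications changes each term by $O(r^c)$. For small $c_3$ the total error is negligible.

For fixed $t$, group the $w$ according to the interval of length $C\kappa$ that contains $w(t)$. Cauchy--Schwarz and translation invariance in $x$ then give
\[
\mathbb E_{x,t}\sum_{w,w'}\mu_w(x)\mu_{w'}(x)\,\1_{\{|(w-w')(t)|\le C\kappa\}}\ge1/Q .
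\]
We have $\sum_w\mu_w\le1$. By \eqref{nc}, the pairs with $\|w-w'\|>Q\kappa$ contribute at most half, for a suitable $Q$. Hence there are a large union $X^*$ of cubes from a grid of side $r^{3/2}$, and a bounded function $F'$ constant on each of these cubes, such that
\[
X'=\{x\in X_0\cap X^*:\|\tilde F_x-F'_x\|\le Q\kappa\}
\]
has large relative measure in each of them.

\emph{Straightening.} The part of $G$ above $X'$ is large. So \eqref{along} holds with $x(\sigma)\in X'$ for a large set of $(x,t,\sigma)$, $|\sigma|\le1$. We have $x(\sigma)=x+r\sigma v(t)+O(r^2)$. Outside a set of normalized measure $O(r^{1/2})$, these two points lie in the same grid cube. On a large set, therefore,
\[
x+r\sigma v(t)\in X^*,\qquad F'_{x+r\sigma v(t)}(t)=b_{x,t}(\sigma)+O(Q\kappa).
\]
We may assume that $|v(t)|\ge1/Q$. On each line parallel to $v(t)$, keep one base point $x$ whose set of $\sigma$ has nearly maximal measure. After rescaling $\Box$ to unit size, $F'/\kappa$ becomes the function of a system above $X^*$.

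Theorem \ref{flat} gives a polynomial $p'$ with $\|F'-p'\|\le Q\kappa$ on a large subset of $X^*$. It is bounded by $Q$ on $\Box$, so it varies by at most $Qr^{1/2}$ on a grid cube. Thus $\|\tilde F-p'\|\le Q\kappa$ on a large subset of $X'$. Replace $p$ by $p+\omega p'$, and restrict $G$ to this subset. This is the required improvement, and \eqref{approx} follows.

\subsubsection{Reduction of the degree}

For $t\in\Omega$, define a constant coefficient differential operator on $V$-valued functions by
\[
\mathcal L_tp(x)=\prod_\alpha(\partial_\tau-\alpha)\big[p_{x+\gamma(t_\tau)-\gamma(t)}(t_\tau)\big]\Big|_{\tau=0},
\]
where $\alpha$ runs over the distinct values among the $\alpha_j$. The product annihilates $v(t_\tau)$.

For most $(x,t)\in G$, the function \eqref{defect} is $O(r^{\nu-1})$ on a large set of $\sigma$. It is close to a polynomial, so its derivatives of order at most $n$ are bounded by $Qr^{\nu-1}$. Thus $|\mathcal L_tp(x)|\le Qr^{\nu-1-n}$ on a large set. Lemma \ref{vdc} on the rescaled cube gives
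\begin{equation}\label{Lt}
|\nabla_x^i\mathcal L_tp(x)|\le Qr^{\nu-1-n-i}\qquad(x\in\Box,\ t\in\A).
\end{equation}

We claim that, for each $\xi\in\mathbb C^n\setminus\{0\}$, the symbols $\mathcal L_t(\xi)$, $t\in\A$, span the dual of $V\otimes\mathbb C$. Suppose instead that they all annihilate some $w\ne0$. By analyticity,
\[
\exp(\xi\cdot\gamma(t_\tau))\,w(t_\tau)
\]
is then a linear combination of the functions $\exp(\alpha\tau)$, for every $t\in\Omega$. Choose $t$ so that neither $w(t_\tau)$ nor $\xi\cdot v(t_\tau)$ vanishes identically in $\tau$. A nonzero exponential sum with real exponents has bounded logarithmic derivative as $\tau\to+\infty$. But $\xi\cdot v(t_\tau)$ is unbounded. This contradiction proves the claim.

The $d\times d$ minors formed from these symbols thus have no common zero other than $0$. By the Nullstellensatz, the ideal they generate contains all monomials of some degree $D$. This fixes $D$; we take the larger value if there are two components. By Cramer's rule, each derivative of $p$ of order $D$ is a fixed finite combination of derivatives of the $\mathcal L_tp$. So \eqref{Lt} gives $|\nabla^Dp|\le r^{\nu-C}$ on $\Box$. Replacing $p$ by a Taylor polynomial, we may assume that
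\[
\deg p<D,\qquad\|F-p\|\le r^{\nu-C}\ \text{ on }G .
\]

\subsubsection{An exact solution}

We now have $|U(y)\cdot v(t)-p_{y+\gamma(t)}(t)|\le r^{\nu-C}$ on a set of $(y,t)$ of Lebesgue measure at least $r^{n+1}$. Duplicate $t$. The determinant
\[
\mathcal Dp(y,t_0,\dots,t_n)=\det\big(v(t_i),\ p_{y+\gamma(t_i)}(t_i)\big)_{i=0}^n
\]
is then $O(r^{\nu-C})$ on a set of measure $\gtrsim r^{(n+1)^2}$. The map $\mathcal D$ is linear, and it takes values in a fixed finite-dimensional space of analytic functions. By Lemma \ref{vdc}, $p$ lies within $r^{\nu-C}$ of a polynomial $p'$ of degree less than $D$ with $\mathcal Dp'=0$.

Fix $t_1,\dots,t_n$ such that the $v(t_i)$ are linearly independent. Define the polynomial vector field $u$ by $u(y)\cdot v(t_i)=p'_{y+\gamma(t_i)}(t_i)$. Since $\mathcal Dp'=0$, the same identity holds for every $t\in\Omega$. So $u\in\cU$ and $(R_xu)\dot{}=p'_x$. The projection of $G$ has measure at least $r^{n+1}$. This proves Theorem \ref{rigid}, and with it Theorems \ref{single} and \ref{C}. \qed

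\section{Final remarks}\label{final}

\subsection{Polynomial maps: proof of Main Theorem \ref{A}}

Constant terms in $\gamma$ and in the phases can be ignored. Let $\Gamma(t)=(t^\beta)_{1\le|\beta|\le d}$, and let $V$ be the span of these monomials. The pair $(\Gamma,V)$ is admissible, since a polynomial identity on a half-line holds everywhere. So Theorem \ref{C} applies to it.

We transfer the bound by the method of descent \cite[Chapter XI]{St}. Write $\gamma=L\Gamma$ with $L$ linear. Restrict the truncations to $|t|\le R$, and let $R'\ge\sup_{|t|\le R}|\Gamma(t)|$. Put $f_x(z)=f(x+Lz)\1_{|z|\le2R'}$. For the restricted operators,
\[
\cC_{\gamma,V}f(x+Lz)=\cC_{\Gamma,V}f_x(z)\qquad(|z|\le R').
\]
Take $p$-th powers, integrate in $z$ and $x$, and let $R\to\infty$. The resulting constant depends only on $k,d,p$. \qed

\subsection{Real exponents: proof of Main Theorem \ref{B}}

Conditions (A0) and (A1) hold because the exponents are positive and distinct. If $(*)$ holds, we apply Theorem \ref{C}.

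Suppose that $(*)$ fails. By symmetry, we may assume that $R_x\phi(t)=P_x(t)$ for $t>0$, and that
\[
\psi_x(t)=P_x(-t)-R_x\phi(-t),\qquad t>0,
\]
does not vanish identically in $(x,t)$. This is a finite sum of positive powers of $t$, whose coefficients are polynomials in $x$. So $\psi_x\ne0$ for almost every $x$.

Let $f_N=e(N\phi)\chi$, where $\chi\in C_c^\infty$ equals $1$ on a large ball. The norm $\|f_N\|_p$ does not depend on $N$. For $|x|\le1$, the principal value integral with phase $NP_x$ equals
\[
e(N\phi(x))\int_0^1\big(1-e(N\psi_x(t))\big)\frac{dt}t+O(1).
\]
The integrand has nonnegative real part. For every $\eta>0$, its integral over $[\eta,1]$ tends to $\log(1/\eta)$ as $N\to\infty$, by Lemma \ref{vdc}. So the displayed quantity tends to infinity in modulus for almost every $|x|\le1$. Fatou's lemma rules out any $L^p$ bound. \qed

\medskip

It remains to check Remark \ref{examples}. The polynomials that resonate on a half-line form a translation invariant vector space. If this space contains a nonconstant polynomial, then taking differences produces a nonzero linear form in it. This forces some $\alpha$ to equal some $\beta$. So $(*)$ holds when there is no such coincidence. For $\gamma(t)=(t,t|t|)$ and $\phi=x_1^2+x_2$, we have
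\[
R_x\phi(t)=2x_1t-t^2+t|t| .
\]
This equals $2x_1t$ exactly when $t\ge0$, so $(*)$ fails for $V=\R t$.

\subsection{The rate of decay at one scale}

The range $1<p<\infty$ in Main Theorem \ref{A} cannot be enlarged, as the Hilbert transform shows. We do not claim that the rate in Theorem \ref{single} is sharp. In the non-resonant monomial case, \cite{HL1} obtains a power saving in the size of the phase, whereas we prove only the rate $\exp(-m^c)$ at distance $2^m$ from the resonances. The loss comes from Step 2 of Lemma \ref{add}. We have not determined whether the rate $2^{-cm}$ holds in general.

\begin{thebibliography}{99}

\bibitem{AMPY} T. C. Anderson, D. Maldague, L. B. Pierce and P.-L. Yung, \emph{On polynomial Carleson operators along quadratic hypersurfaces}, J. Geom. Anal. 34 (2024).

\bibitem{B1} L. Becker, \emph{Maximal polynomial modulations of singular Radon transforms}, J. Funct. Anal. 286 (2024), 110299.

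\bibitem{B2} L. Becker, \emph{A degree one Carleson operator along the paraboloid}, preprint, 2023.

\bibitem{BGH} D. Beltran, S. Guo and J. Hickman, \emph{On a planar Pierce--Yung operator}, preprint, 2024.

\bibitem{Ca} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966), 135--157.

\bibitem{CDR} M. Christ, P. Durcik and J. Roos, \emph{Trilinear smoothing inequalities and a variant of the triangular Hilbert transform}, Adv. Math. 390 (2021).

\bibitem{DR} J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal and singular integral operators via Fourier transform estimates}, Invent. Math. 84 (1986), 541--561.

\bibitem{Fe} C. Fefferman, \emph{Pointwise convergence of Fourier series}, Ann. of Math. 98 (1973), 551--571.

\bibitem{Go} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem for arithmetic progressions of length four}, Geom. Funct. Anal. 8 (1998), 529--551.

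\bibitem{GT} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. 51 (2008), 73--153.

\bibitem{GPRY} S. Guo, L. B. Pierce, J. Roos and P.-L. Yung, \emph{Polynomial Carleson operators along monomial curves in the plane}, J. Geom. Anal. 27 (2017).

\bibitem{HL1} M. Hsu and V. Lie, \emph{On a Carleson--Radon transform (the non-resonant setting)}, arXiv:2411.01660.

\bibitem{HL2} M. Hsu and V. Lie, \emph{On the resonant Carleson--Radon transform in all dimensions. The degree one resonant case}, arXiv:2606.27219.

\bibitem{Hu} R. A. Hunt, \emph{On the convergence of Fourier series}, in Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, 235--255.

\bibitem{Kn} M. Kneser, \emph{Summenmengen in lokalkompakten abelschen Gruppen}, Math. Z. 66 (1956), 88--110.

\bibitem{Li} V. Lie, \emph{The polynomial Carleson operator}, Ann. of Math. 192 (2020), 47--163.

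\bibitem{PY} L. B. Pierce and P.-L. Yung, \emph{A polynomial Carleson operator along the paraboloid}, Rev. Mat. Iberoam. 35 (2019), 339--422.

\bibitem{RRT} J. L. Rubio de Francia, F. J. Ruiz and J. L. Torrea, \emph{Calder\'on--Zygmund theory for operator-valued kernels}, Adv. Math. 62 (1986), 7--48.

\bibitem{Sa} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012), 627--655.

\bibitem{Sj} P. Sj\"olin, \emph{Convergence almost everywhere of certain singular integrals and multiple Fourier series}, Ark. Mat. 9 (1971), 65--90.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton Univ. Press, 1993.

\bibitem{SW} E. M. Stein and S. Wainger, \emph{Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. 8 (2001), 789--800.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge Univ. Press, 2006.

\bibitem{Zha} J. Zhang, \emph{Oscillatory integral operators along the paraboloid and applications}, arXiv:2610.14841.

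\bibitem{Zhu} A. Zhu, \emph{Homogeneous polynomial Carleson operators along the paraboloid}, arXiv:2611.05931.

\bibitem{ZK} P. Zorin-Kranich, \emph{Maximal polynomial modulations of singular integrals}, Adv. Math. 386 (2021).

\end{thebibliography}

\end{document}
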